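\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\G}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\val}{\operatorname{val}}
\renewcommand{\L}{\mathcal L}

\title[Linear series with negative Brill-Noether number]{Linear series with negative Brill-Noether number in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The moduli space of curves of genus $g$ with a linear series of degree $d$ and rank $r$ has expected dimension $3g-3+\rho$, where $\rho$ is the Brill-Noether number. We prove that, with finitely many exceptions, it has a generically smooth component of this dimension for every triple $(g,r,d)$ with $r\geq 5$, $g-d+r\geq 6$ and $-3g+3\leq\rho<0$. The range of $\rho$ is optimal, and the rank may grow with the genus. The curves are obtained by smoothing metrized complexes of rational curves whose underlying graph is a circular ladder, with edge lengths found by Diophantine approximation. In expected dimension zero the last modulus is removed by a $2$-adic argument. As an application, we obtain unobstructed and infinitesimally rigid maps from curves of large genus to projective space.
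\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The following problem about projective curves with negative Brill-Noether number is recorded in \cite{Ke}:

\begin{quote}
``Find a function $\beta(g)$ (probably linear in $g$), which ensures the existence of a component [\dots] of the expected dimension [\dots]''
\end{quote}

It has a counterpart for linear series, which goes back to Sernesi \cite{Se} and to Eisenbud and Harris \cite{EH}. Let $\G^r_{g,d}$ be the moduli stack of smooth curves of genus $g$ with a $\g^r_d$, over an algebraically closed field of characteristic zero, and put $\rho=g-(r+1)(g-d+r)$. Each component of $\G^r_{g,d}$ has dimension at least $3g-3+\rho$. When $\rho\geq0$, classical Brill-Noether theory provides a component of exactly this dimension. When $\rho<0$, the dimension count leaves room for one as long as $\rho\geq-3g+3$, and one would like to know how much of this range occurs.

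\medskip

Sernesi constructed such components for $-\rho<g-d+r$. Among later improvements, Pareschi \cite{Pa} treated space curves, and Lopez \cite{Lo} reached $-\rho\leq(2-\frac6{r+3})g-O_r(1)$. The closest result to ours is due to Pflueger \cite{Pf}. Using limit linear series on curves of compact type, he found components of the expected dimension for $\rho\geq-g+3$, and for $\rho\geq-C_rg+O(g^{5/6})$, where $C_r\to3$ as $r\to\infty$.

\medskip

Degenerations of compact type cannot reach the end of the range, since each separating node contributes a free modulus to the resulting family. Amini and Baker \cite{AB} extended the notion of a limit linear series to arbitrary dual graphs by means of metrized complexes of curves. In that setting a linear series can impose linear relations on the edge lengths, so the smoothing parameters of the nodes need not be wasted. The purpose of this paper is to show that all of them can be used.

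\begin{thm}\label{thm:main}
There is an absolute constant $g_0$ with the following property. Suppose that $g\geq g_0$, $r\geq5$, $g-d+r\geq6$, and
\[
-3g+3\leq\rho<0 .
\]
Then $\G^r_{g,d}$ has a generically smooth component of dimension $3g-3+\rho$. A general point of this component is a complete series with surjective Petri map. In particular, the image of the component in $\mathcal M_g$ has codimension exactly $-\rho$.
\end{thm}

Since $g_0$ does not depend on $r$, the theorem includes the series of degree close to $g-1$, whose rank is of order $\sqrt g$. At the endpoint of the range it gives the following.

\begin{cor}\label{cor:rigid}
Suppose that $g\geq g_0$, $r\geq5$, $d\leq g-1$ and $\rho=-3g+3$. Then there are a smooth curve $X$ of genus $g$ and a nondegenerate map $f:X\to\PP^r$ of degree $d$ whose normal sheaf satisfies $H^1(N_f)=0$ and $H^0(N_f)=\mathfrak{pgl}_{r+1}$.
\end{cor}

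We do not prove that our series are very ample, so Theorem~\ref{thm:main} is not a statement about the Hilbert scheme. Nor do we treat $r\leq4$ and the residual cases. The constant $g_0$ given by the proof is very large.

\subsection{Notation}

By Serre duality we may assume that $d\leq g-1$. The following notation is fixed from now on.

\begin{itemize}
\item $a=r+1$ and $b=g-d+r$. Thus $6\leq a\leq b$ and $b>\sqrt g$.
\item $N=3g-3+\rho=4g-3-ab$ is the expected dimension.
\item A \emph{row} is an element of $\{1,\dots,a\}$. We put $s=a$ if $a\leq10$, and $s=6$ otherwise. The rows $1,\dots,s$ are \emph{special} and the others are \emph{ordinary}.
\item $e_j$ is a basis vector, $\one_S$ an indicator vector, $\one=(1,\dots,1)$, and $\Lambda=\ZZ^a/\ZZ\one$.
\item $Q=10^4$, $H=b/Q$, and $M=\lfloor b^{1/(20Q)}\rfloor$.
\item $\sigma>0$ is a small absolute constant, $w>0$ is small in terms of $\sigma$, and $\varepsilon=w^2$. The genus is large in terms of both.
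\item $\K=\mathbb C_2$, with $\val(2)=1$.
\end{itemize}
Implied constants are absolute, and depend on $\sigma$ or $w$ only where a subscript says so.

\subsection{Overview}

We look for a curve with $a$ linearly equivalent effective divisors $Z_1,\dots,Z_a$, one for each row. Its skeleton will be a circular ladder with $g-1$ quadrilateral faces. In general each $Z_j$ needs a point on each face, and every exception imposes one condition. A face brings four parameters, namely three edge lengths and a gluing parameter for the line bundle. We therefore arrange for four of the $Z_j$ to miss a typical face. This extends the lattice path description of divisors on a chain of loops \cite{CDPR}, and the use of torsion points on elliptic chains in \cite{EH,Pf}.

\medskip

Section~\ref{sec:schedule} specifies which rows miss which face. At any given place, all but boundedly many rows are kept in two bunches with equal slopes. This is what makes the argument uniform in $r$. In Section~\ref{sec:ladder} we choose the slopes and show that the resulting linear equations have a solution in positive edge lengths.

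\medskip

In Section~\ref{sec:smoothing} we smooth the resulting metrized complex. The method is that of lifting theorems for transverse tropical data, as in \cite{CJP,CFPU}. It leaves the overall scale of the graph free. To remove this last parameter when $N=0$, we let five of the $Z_j$ miss one face. The extra condition is a form of Speyer's well-spacedness condition \cite{Sp}, and in our situation it says that two distances differ by $\val(2)$. Two elementary lemmas are proved in the Appendix.

\section{Schedules}\label{sec:schedule}

Throughout Sections~\ref{sec:schedule} and~\ref{sec:ladder} we assume that $N\geq0$ and $-\rho\geq b$.

\subsection{Definitions and statement}

A \emph{schedule} is a cyclic sequence of \emph{steps}. Step $n$ consists of a set of rows $S_n$, a vector of \emph{positions} $V_n\in\ZZ^a$, and a vector $z_n\in\{0,1,2\}^a$, subject to
\[
V_{n+1}=V_n+\one-z_n .
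\]
After a full turn, $V$ is only required to return to its initial value in $\Lambda$. The entry $z_{n,j}$ will be the number of points of $Z_j$ on face $n$.

A \emph{bunch} is a maximal set of rows with the same position. Each row of $S_n$ is required to be alone in its bunch. In a \emph{normal} step, $z_{n,j}$ is $0$ for $j\in S_n$ and $1$ otherwise. We allow three kinds of departure from this rule.
\begin{itemize}
\item In a \emph{crossing}, some bunch $J$ has position $V_{n,i}+1$ with $i\in S_n$, and its rows have $z_{n,j}=2$.
\item In a \emph{doubling}, some rows outside $S_n\cup S_{n+1}$ have $z_{n,j}=2$.
\item In a \emph{pin}, one row outside $S_n$ has $z_{n,j}=0$.
\end{itemize}
A \emph{relation} at step $n$ is a primitive integer vector $k$, indexed by the bunches, with $k\cdot\one=0$, $\|k\|_\infty\leq M$ and $|k\cdot V_n|\leq M$.

\medskip

Put $\kappa=1/\sqrt5$ and $f_u=\one-e_u\in\RR^s$, with $u$ read modulo $s$. Define $Y_1,\dots,Y_{s+1}\in\RR^s$ by
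\[
Y_t-Y_{t-1}=sf_t+\kappa(f_1+\dots+f_s),\qquad Y_1+\dots+Y_s=0 .
\]
Modulo $\one$, the coordinates of $Y_t$ are $s,s-1,\dots,1$, in cyclic order starting from coordinate $t+1$. Hence $Y_1,\dots,Y_s$ span a hyperplane which does not contain $\one$. Let $\phi$ be the linear form vanishing on it with $\phi(\one)=1$. Then $\phi(e_2)=1+\kappa(s-1)/s$ is irrational. Summing the increments shows that all coordinates of $Y_1$ are at most $-10$, and all coordinates of $Y_{s+1}$ are at least $10$.

\begin{prop}\label{prop:schedule}
There is a schedule with $g-1$ steps and the following properties.
\begin{enumerate}
\item Every row $j$ has $\sum_nz_{n,j}=d$. The number of steps with $z_{n,j}=0$ is $b-1$ if $j$ is special, and $b$ if $j$ is ordinary.

\item At each step there are at most $Q+20$ bunches, and their positions differ by $O(H)$. The positions of the rows of $S_n$ differ by at least $H/3$, and $1\leq|S_n|\leq4$. If $|S_n|=4$, the sets $S_n\setminus S_{n-1}$ and $S_n\setminus S_{n+1}$ are nonempty and disjoint, and do not cover $S_n$. If $|S_n|=3$, one of them is a nonempty proper subset of $S_n$.

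\item Each step has at most one relation $k$ up to sign. If there is one, there is a designated bunch $J$, disjoint from $S_{n-1}\cup S_n\cup S_{n+1}$, with $k_J>0$. Suppose that $k_J=1$ and that $k$ vanishes on all other bunches outside $S_n$. Then $k\cdot V_n\notin\{0,1\}$, unless the step is a crossing or a pin. The neighbors of a crossing are normal.

\item There are $s$ steps, called \emph{junctions}, which have no relation and satisfy $|S_n|=3$ and $|S_n\setminus S_{n-1}|=1$. They divide the schedule into \emph{arcs} of at least $H$ steps, arc $t$ ending with junction $t$. At each junction the ordinary rows form one bunch. They are all doubled at junction $s$, and all other doublings are in arc $1$, before its junction. Let $W_t\in\ZZ^s$ be the positions of the special rows at junction $t$, measured from the ordinary bunch if there is one. Then
\[
W_t=HY_t+O(wH),\qquad\sum_tW_t=O(1),\qquad\Bigl|\phi\Bigl(\sum_tW_t\Bigr)+\frac34\Bigr|<\frac18 .
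\]

\item If $N>0$ there is no pin. If $N=0$, then $|S_n|=4$ except at the junctions, and there is one pin. It lies in arc $1$, at most $b/25$ steps after junction $1$, and the two steps on either side of it are normal. At the pin and its two neighbors the relation is
\[
k=e_j+2e_i+e_{i'}-4e_{i''},
\]
where $J=\{j\}$ is the exceptional row of the pin, and $k\cdot V_n$ takes the successive values $3,0,0$. The rows $i,i',i''$ lie in $S_n$ at these three steps, except for $i$ at the first and $i'$ at the last.
\end{enumerate}
\end{prop}

\subsection{Phases}

Let $I$ be a set of at least five rows. A \emph{word} on $I$ is a sequence of $4$-element subsets of $I$, each obtained from the previous one by exchanging one element, in which the element that has just entered is never the next to leave. The \emph{standard word} consists of the successive intervals of length four in a cyclic ordering of $I$. By Lemma~\ref{lem:words}, two words can be joined by a connecting word of bounded length, and by a longer one in which the number of occurrences of each row is prescribed.

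A \emph{phase} is a stretch of normal steps and crossings, possibly with a pin, in which the $S_n$ form a word on $I$. The rows of $I$ are \emph{active} and the other bunches are \emph{idle}. We call $V$ \emph{generic} if
\begin{equation}\label{eq:generic}
|k\cdot V|\geq M^{3Q}/2
\end{equation}
for all nonzero integer vectors $k$, indexed by the bunches, with $k\cdot\one=0$ and $\|k\|_\infty\leq M^{5/2}$.

\begin{lemma}\label{lem:phase}
Suppose that $V$ has at most $Q+20$ bunches, that the rows of $I$ are alone in their bunches, and that \eqref{eq:generic} holds for those $k$ with $k\cdot\one_I=0$. Then there is an arbitrarily long phase on $I$ starting at $V$ which satisfies property {\rm(3)}, and whose positions have the form $V+t\one_I+O(M^{Q+30})$ with $t\geq 0$.
\end{lemma}

\begin{proof}
As long as the estimate on the positions holds, there is at most one primitive $k$, up to sign, with $k\cdot\one=0$, $\|k\|_\infty\leq M$ and $|k\cdot V_n|\leq M^5$. Moreover $k\cdot\one_I\neq0$. Indeed, otherwise $k$, or a combination of two such vectors, would contradict \eqref{eq:generic}. So a relation is nonzero on some idle bunch $J$.

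Only vectors $k$ which equal $e_J$ on the idle bunches, and have at most four nonzero entries on $I$, can violate (3). If $k=e_J-e_i$, then $k\cdot V_n$ never increases. When it equals $1$ and $i\in S_n$, we make the step a crossing, and the value jumps to $-1$.

Call the remaining vectors of this kind \emph{walls}. We follow the standard word, along which $m=k\cdot V_n$ decreases by $4$ per period and fluctuates by $O(M)$. When $m$ first drops below $M^3$ for some wall, we make the following detour.

Choose five rows of $I$ containing the support of $k$ in $I$. The five entries of $k$ have sum $-1$, one of them is $0$, and the negative ones have sum at most $-2$. So the two smallest have sum at most $-2$. Consider the word of period three on these five rows which omits in turn the three rows with the largest entries. Omitting row $x$ decreases $m$ by $1+k_x$. One period therefore decreases $m$ by some $D$ with $4\leq D=O(M)$, and $m$ takes at most three values modulo $D$. For a suitable initial residue it never vanishes.

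We can reach any initial residue by a connecting word of length $O(M)$. To see this, note that adding $\one_S$ to the vector of occurrences in Lemma~\ref{lem:words} decreases $m$ by one, if $S$ is a $4$-set containing the support of $k$ in $I$. We follow the periodic word until $m<-M^3$, and then rejoin the standard word.

A detour takes $O(M^3)$ steps, during which all other walls have $|m|>M^5$. Hence detours do not overlap, and no wall is met twice. There are $O(M^{Q+20})$ walls, which proves the estimate on the positions.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:schedule}}

If $N\leq12$, put $N_0=N$. Otherwise write $N=N_0+8+12h$ with $1\leq N_0\leq12$ and $h\geq0$. Define $g'$ by $N_0=4g'-3-ab$. We first build a schedule with $g'-1$ steps.

\subsubsection{Parameters}
We use integers $c_{t,u}$ for $1\leq t\leq s+1$ and $1\leq u\leq s$, with
\[
c_{s,u}=-\sum_{t<s}c_{t,u},\qquad c_{s+1,u}=c_{1,u}+c_0,\qquad\sum_uc_{t,u}f_u=HY_t+O(wH).
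\]
We also use integers $\gamma_m$ within $wH$ of $H$, periodic in $m$ with period $2Q$. There are fewer than $3Q$ free parameters, each ranging over an interval of length at least $wH$. We choose them so that every nonzero integer linear form in $b$ and the free parameters, with coefficients at most $M^3$, has absolute value at least $M^{3Q}$. This is possible, because there are $O(M^{9Q+3})$ forms and each excludes a proportion $O_w(M^{3Q}/H)$ of the choices.

Consequently a position vector is generic if the differences between one bunch and the others are, up to $O(M^{2Q})$, linearly independent integer forms in $b$ and the parameters with bounded coefficients.

\subsubsection{The tour}
To \emph{truncate} a step of a standard word is to delete from $S_n$ the row which is about to leave. Isolated truncations are compatible with (2). Each junction will be a truncated step in a short stretch of the standard word on the special rows.

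We begin with junction $1$, placing the special rows at $\sum_uc_{1,u}f_u$ and the ordinary rows at $0$. If $N_0>1$, we make $N_0-1$ further isolated truncations. Then, for $t=2,\dots,s+1$, we run $s$ phases. In the $u$-th of them the special rows other than $u$ are active, and they rise by $c_{t,u}-c_{t-1,u}$, up to the error in Lemma~\ref{lem:phase}. For $t\leq s$, junction $t$ follows these phases.

Between two phases, the special positions are $\sum_uc_{t(u),u}f_u+O(M^{2Q})$ with $t(u)\in\{t-1,t\}$. So the position vector is generic, and no relation occurs along the connecting words. The active rows are always at least $H/3$ apart, since $\kappa<1/2$. Each special row is crossed once by each of the others, and each crosses the ordinary bunch once. The tour takes fewer than $400H=b/25$ steps.

We make two adjustments. First, we shorten each of the $s$ phases before junction $s$ by $M^{2Q}$. By Lemma~\ref{lem:words} we can then give $\sum_tW_t$ any bounded value in a suitable coset of $4\ZZ^s$. Since $\phi(\one)=1$ and $\phi(e_2)$ is irrational, some such value satisfies (4).

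Second, suppose that $N=0$, and consider the phase with $t=s+1$ and $u=1$. Let $j=1$, and let $i,i'',i'$ be the three highest active rows, in descending order. For the wall $k$ in (5), the value $k\cdot V_n/H$ goes from about $3$ to about $3-s$, with errors less than $2$. So this wall is met. In its detour we omit $i$, then a row with entry $0$, then $i'$, which decreases $m$ by $3$, $1$, $2$. We choose the residue so that one of the middle steps has $m=0$, and make that step the pin, with $z_{n,j}=0$. The other middle steps have $m=6,12,\dots$ or $m=-5,-11,\dots$, so (3) and (5) hold.

\subsubsection{The convoy}
If there are ordinary rows, there are at least five. We now activate them one after another. The $(m+1)$-st starts when the $m$-th has risen by $\gamma_m$, and each stops when it has belonged to exactly $b$ of the sets $S_n$.

Just before a row starts, we double all the other ordinary rows that are still waiting, so that it is one unit above them. When a row other than the first stops, it is one unit below the bunch of rows that have already stopped. We then double that bunch, and the two merge.

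The special rows are active until the fifth ordinary row starts. They become active again when only four ordinary rows have yet to stop. In between, each ordinary row crosses each special row once. Thus there are always at least five active rows, at least $H/3$ apart, and at most $Q+20$ bunches.

Consider a moment just before a row is split off or starts, or just after one stops or merges. The rows in transit are at heights $\gamma_m,\gamma_m+\gamma_{m-1},\dots$, or at heights $b-\gamma_m,b-\gamma_m-\gamma_{m+1},\dots$. The waiting rows are at height $0$, and the stopped rows at height $b$. The heights of the special rows involve the independent parameters $c_{1,u}$. These descriptions hold up to a common shift and an error $O(M^{2Q})$. The errors do not accumulate, because each row is active in $O(1)$ phases, and each idle bunch drops by one unit for each ordinary row.

So the position vector is generic at these moments. After a row is split off, the only vectors violating \eqref{eq:generic} are the multiples of $e_J-e_i$, where $i$ is that row and $J$ is the waiting bunch. The same holds before a merger, with $J$ the stopped bunch. These relations satisfy (3), and Lemma~\ref{lem:phase} applies to each phase.

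\subsubsection{Closing the schedule}
In a last phase all special rows are active. We stop it about $M^{2Q}$ units early, and join it to the initial word by Lemma~\ref{lem:words}, in such a way that each special row has $z_{n,j}=0$ exactly $b-1$ times in all.

We must check the congruence in that lemma. The required number of pairs $(n,j)$ with $z_{n,j}=0$ is $ab-s$. The number of truncations minus the number of pins is $s+N_0-1$. The sum of these two numbers is $4(g'-1)$. So the congruence holds, and there are $g'-1$ steps.

A special row has $z_{n,j}=2$ exactly $r$ times. The $m$-th ordinary row has $z_{n,j}=2$ exactly
\[
s+1+(m-1)+(a-s-m)=a
\]
times. Hence all positions rise by $b-a$ in one turn, and the schedule closes up.

\subsubsection{Refinement}
If $N>12$, we need $g-g'=3h+2$ more steps. The assumption $ab-g\geq b$ gives $h\leq g'-b/3$. So we can find $h+2$ consecutive steps after the tour which, like their neighbors, have $|S_n|=4$.

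Replace each of the $h$ inner sets by its four singletons. Replace the first set $S_n$ by $S_n\setminus\{x\}$ followed by $\{x\}$, where $x\in S_{n-2}\cap S_{n-1}\cap S_n$. Treat the last set symmetrically. Assign a crossing to the piece containing its row $i$, and a doubling to the first piece.

Property (2) is preserved. So is (3): if a relation is supported on $J$ and one piece, it has the same value at that piece as at the original step. The new schedule has $g-1$ steps, and every row has $\sum_nz_{n,j}=g-b+r=d$. \qed

\section{Linear series on circular ladders}\label{sec:ladder}

\subsection{The closure equations}

Let $G$ be the graph with vertices $A_n,B_n$ for $n\in\ZZ/(g-1)$, with \emph{rails} $A_nA_{n+1}$ and $B_nB_{n+1}$, and with \emph{rungs} $A_nB_n$. It is trivalent of genus $g$. Face $n$ is the cycle $A_nA_{n+1}B_{n+1}B_n$. The faces, together with the \emph{long cycle} formed by the $B$-rails, are a basis of $H_1(G,\ZZ)$.

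Row $j$ will have $z_{n,j}$ \emph{zeros} on face $n$. The zeros of a crossed bunch will be vertices of the face. All other zeros will be interior points of rails, with at most one zero of each row on each rail. We record these by vectors $z^A_n,z^B_n\in\{0,1\}^a$.

The two rails of face $n$ will have initial slopes $p_n,q_n\in\Lambda$. The $j$-th coordinate of the slope drops by one at each zero of row $j$. Away from crossings we require $p_n+q_n=V_n$, and we give the rung $A_{n+1}B_{n+1}$ the slope
\begin{equation}\label{eq:u}
u_{n+1}=p_n-z_n^A-p_{n+1}.
\end{equation}
The slopes are then balanced at the vertices.

Fix a face. We drop the index $n$, and mark the data of the neighboring faces by superscripts $\pm$. Let $\alpha,\beta$ be the lengths of the rails. Let $\ell^-,\ell^+$ be the lengths of the first and second rung, and $u^-,u^+$ their slopes. Let $y_j^A$ and $y_j^B$ be the distances from the zeros of row $j$ to the far ends of the rails, or $0$ if there is no such zero, and put $y=y^A-y^B$. The slopes define a map from $G$ to $\Lambda\otimes\RR$ exactly when
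\begin{equation}\label{eq:face}
\alpha p-\beta q+\ell^+u^+-\ell^-u^-=y
\end{equation}
for every face, and
\begin{equation}\label{eq:long}
\sum_n(\beta_nq_n-y_n^B)=0 .
\end{equation}
Both are equations in $\Lambda\otimes\RR$. We call $\alpha+\beta$ the \emph{size} of the face.

\subsection{Choice of the slopes}

Put $\bar\theta=1/3$, except on the face before the pin, where $\bar\theta=(2-\sigma)/3$. Put
\[
(\bar\ell^-,\bar\ell^+)=
\begin{cases}
(\sigma\varepsilon,0)&\text{at a junction,}\\
(\varepsilon,\sigma\varepsilon)&\text{in arc $1$, at least two steps before the pin,}\\
(\sigma\varepsilon,\varepsilon)&\text{otherwise.}
\end{cases}
\]
The second case occurs only when $N=0$. Define vectors in $\RR^S$ by
\[
X^+=\sigma\one_{S\setminus S^+},\qquad X^-=(1-\sigma-\bar\theta^-)\one_{S\setminus S^-}.
\]

For each face we choose a target $(\theta^0,x^0)$, where $x^0$ is a real vector indexed by the bunches. We require that $|\theta^0-\bar\theta|\leq w$, that
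\begin{equation}\label{eq:target}
x^0=\bar\ell^+X^+-\bar\ell^-X^-\quad\text{on }S,
\end{equation}
and that $x^0$ be within $w$ of $\sigma$ on all other bunches except $J$. If the step has a relation $k$, we also require
\begin{equation}\label{eq:cong}
k\cdot(x^0+\theta^0V)\in\ZZ .
\end{equation}

Except at crossings and at the pin, we can do this with $x_J^0$ at distance at least $w/10$ from $0$ and from $-\theta^0$ in $\RR/\ZZ$. There are three cases.
\begin{itemize}
\item If $k_J\geq2$, the solutions $x^0_J$ of \eqref{eq:cong} form a coset of a nontrivial subgroup, while the excluded points lie in an arc of length less than $1/2$.
\item If $k_J=1$ and $k$ is nonzero on another bunch outside $S$, we vary $x^0$ on that bunch. In its interval of length $2w$, the excluded set has measure less than $w$.
\item Otherwise $k\cdot V\notin\{0,1\}$ by (3). Then $x_J^0$ and $x_J^0+\theta^0$ are affine functions of $\theta^0$ with nonzero integer slopes, and we vary $\theta^0$ in the same way.
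\end{itemize}
We take the representative $x^0_J\in(-\theta^0,1-\theta^0)$. At a crossing we take any solution of \eqref{eq:cong}.

On the three faces in (5) we make a specific choice instead. We take $\theta^0=\bar\theta$, and determine $x^0_j$ by requiring the integer in \eqref{eq:cong} to be $2,0,0$, respectively. Then $x_j^0=-\sigma+O(w)$ on the two outer faces, and $x^0_j=O(\varepsilon)$ at the pin.

\medskip

Lemma~\ref{lem:kronecker} now gives, for each face, a slope $p\in\Lambda$ which is constant on bunches and satisfies
\begin{equation}\label{eq:p}
p=\theta V+x,\qquad|\theta-\theta^0|\leq M^{-1/3},\qquad\|x-x^0\|_\infty\leq M^{-1/3}.
\end{equation}
Put $q=V-p$. A row with one zero has it on the $A$-rail if $x_j>0$, and on the $B$-rail if $x_j<0$. A doubled row has a zero on each rail. The final slope of the $A$-rail is then
\[
p-z^A=\theta V^++x',\qquad\text{where }x'=x+\theta z-z^A .
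\]

At a crossing of $J$ by $i$, we redefine the $j$-th coordinates of $p,q,u^-,u^+$, for $j\in J$, to be equal to the $i$-th coordinates. On the preceding face, $x'_i$ and $x'_j$ lie in $(\theta-1,\theta)$. So the final slopes of row $j$ on the two rails exceed those of row $i$ by $(1,0)$ or $(0,1)$. On the following face, $x_i$ and $x_j$ lie in $(-\theta,1-\theta)$. So the initial slopes differ by $(-1,0)$ or $(0,-1)$. Balancing is therefore restored by giving row $j$ one zero at an endpoint of each rung of the crossing face. The component of \eqref{eq:face} along $e_j-e_i$ vanishes identically on that face.

On the face before the pin we have $(k\cdot p,k\cdot q)=(2,1)$. Row $i$ has its zero on the $A$-rail and row $j$ on the $B$-rail, so $k$ annihilates both final slopes. It also annihilates $p$ and $q$ on the next two faces. Hence it annihilates the slopes of all four edges of the pin, and the component of \eqref{eq:face} along $k$ vanishes identically there. We call these components, at the crossings and the pin, the \emph{trivial equations}.

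\subsection{Edge lengths}

The zeros of one row cut each edge into one or two \emph{segments}. Let $l_e$ be the least length of a segment of the edge $e$, over all rows. When $N=0$, let $d_1=y_i^A$ and $d_2=y_j^B$ be the distances from the zeros of rows $i$ and $j$, on the face before the pin, to the pin.

\begin{prop}\label{prop:lengths}
For a suitable choice of targets, the nontrivial equations among \eqref{eq:face} and \eqref{eq:long} are linearly independent, and have a rational solution with all $l_e>0$. When $N=0$, the following also hold.
\begin{enumerate}
\item[(i)] The solution satisfies $d_2-d_1=1$. It is determined by this equation and by the locations of the zeros of doubled rows on the $B$-rails of arc $1$.
\item[(ii)] There is $c=c(\sigma,w)>0$ such that $l_e\geq c\,2^mM^{1/4}$ on every face of arc $1$, other than its junction, at distance $m$ from the pin. All other edges have $l_e\geq2^g$.
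\end{enumerate}
\end{prop}

\begin{proof}
\emph{A single face.} Normalize the size to be $1$, and represent $V$ by a vector with entries $O(H)$. By \eqref{eq:u} and \eqref{eq:p},
\[
u^+=(\theta-\theta^+)V+\xi^+,\qquad u^-=(\theta^--\theta)V+\xi^-,
\]
where
\[
\xi^+=x'-x^+-(\theta-\theta^+)z,\qquad\xi^-=(x')^--x .
\]
For the rows of a bunch crossed on a neighboring face these formulas change by $O(1)$. In all cases $\xi^\pm=O(1)$, and $\xi^\pm=-X^\pm+O(w)$ on $S$. Leaving aside the rows which correspond to trivial equations, \eqref{eq:face} becomes
\begin{equation}\label{eq:y}
y=x+\ell^+\xi^+-\ell^-\xi^-+\tau V+\tau'\one .
\end{equation}
Here $\tau'$ is free, and the unknown $\beta$ has been replaced by
\[
\tau=\theta-\beta+\ell^+(\theta-\theta^+)-\ell^-(\theta^--\theta).
\]

We need $y=0$ on $S$. By \eqref{eq:target}, this holds up to $O(w\varepsilon)$ when $\ell^\pm=\bar\ell^\pm$ and $\tau=\tau'=0$. The vectors $X^+,X^-,V/H,\one$ span $\RR^S$, with a maximal minor bounded below in terms of $\sigma$. Indeed, if $|S|=4$, then by (2) the vectors $X^+,X^-,\one$ span the functions which agree on a certain pair of rows, and $V/H$ differs by at least $1/3$ on that pair. The cases $|S|\leq3$ are similar, and at a junction $X^+$ is not needed.

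So there is an exact solution in which $\ell^\pm-\bar\ell^\pm$, $H\tau$ and $\tau'$ are $O_\sigma(w\varepsilon)$, with $\ell^+=0$ at a junction. It has $\beta=\theta+O(\varepsilon)$ and $y=x+O(\varepsilon)$. Since $\varepsilon=w^2$, each single zero lies on its assigned rail, at distance at least $w/20$ from the ends. For a doubled row we can choose $y^B_j$ so that both zeros are at distance at least $w/100$ from the ends.

At a junction there is also a bounded solution of the homogeneous equations with $\ell^-=0$ and $\ell^+=1$. So $\ell^+$ may be given any sufficiently small positive value there.

Since $\ell^-\neq0$, equation \eqref{eq:y} shows that on $S$ the vector $\xi^-$ lies in the span of $x,\xi^+,V,\one$, and at a junction in the span of $x,V,\one$. Hence the nontrivial equations of a face are independent in the unknowns $\alpha,\beta,y,\ell^+$, and at a junction in the unknowns $\alpha,\beta,y$. Taking the faces in order, ending with a junction, we see that all the nontrivial equations \eqref{eq:face} are independent.

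\medskip

\emph{The pin.} On the face before the pin, $x_j^0=\sigma-2x_i^0+O(\varepsilon)$. Solve \eqref{eq:y} with all $(\theta,x)$ replaced by their targets, and call the result $y^0$. Then
\[
-y^0_j-y^0_i=x_i^0-\sigma+O(\varepsilon)
\]
is a continuous function of $x_i^0\in[\sigma-w,\sigma+w]$. The targets of the other faces do not depend on $x_i^0$. We choose $x_i^0$ so that this function equals $M^{-1/4}$. The actual solution of size $1$ then has
\begin{equation}\label{eq:delta}
d_2-d_1=M^{-1/4}+O_w(M^{-1/3}).
\end{equation}

\medskip

\emph{The long cycle.} Within each arc, rescale the solutions just found so that they agree on common rungs. The ratio of consecutive sizes is between $1/(2\sigma)$ and $2/\sigma$. The exception is the part of arc $1$ before the pin, where the sizes decrease at the same rate and then turn. We obtain solutions of \eqref{eq:face} depending linearly on one scale $\lambda_t$ for each arc, and on the distances $y^B_j$ of the ordinary rows at junction $s$.

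A face contributes its size times $\beta(1-\theta)V+O(1)$ to \eqref{eq:long}. At a junction the error is $O(\sigma)$, apart from the $y^B_j$. The positions $m$ steps before a junction differ from those at the junction by $O(m)$. The first rung of each arc, and the decreasing part of arc $1$, are exponentially small in $H$ compared with the junction ending that arc. Thus we can normalize $\lambda_t$ so that junction $t$ has size $(9/2+O(\sigma))\lambda_t$ when the scales are comparable, and \eqref{eq:long} reads
\[
\sum_t\lambda_t\Delta_t=\sum_{j>s}y_j^Be_j\quad\text{in }\Lambda\otimes\RR,\qquad\Delta_t=(W_t,0)+O(\sigma).
\]

Look first at the special rows. By (4), the solutions form a line, spanned by a vector with $\lambda_t=1+O(1/H)$. For this vector the special coordinates of $\sum\lambda_t\Delta_t$ have a common value $\nu$. Since $\phi(W_t)=O(wH)$,
\[
\nu=\phi\Bigl(\sum_tW_t\Bigr)+O(\sigma).
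\]
The remaining equations give $y_j^B=-\nu+O(\sigma)\in(1/2,1)$, and $y_j^A=y_j^B+O(\sigma)$. The rails of junction $s$ have lengths close to $3$ and $3/2$, so these zeros are interior points.

We have found a positive solution. We have also shown that \eqref{eq:long} imposes $r$ independent conditions on the solutions of \eqref{eq:face}.

\medskip

Suppose that $N=0$. By \eqref{eq:delta} we can rescale so that $d_2-d_1=1$, and the face before the pin then has size about $M^{1/4}$. At least $g-1-b/25$ faces of increasing size follow it, while the other arcs have at most $b/25$ faces. Since $g\geq b$, this gives (ii).

A solution of the homogeneous system in (i) vanishes on the face before the pin, by \eqref{eq:delta}. It therefore vanishes on arc $1$ up to the junction. So it belongs to the family above with $\lambda_1=0$, and is zero. Finally, all the equations have integer coefficients, so in every case there is a rational solution close to the one constructed.
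\end{proof}

\section{Smoothing}\label{sec:smoothing}

\subsection{Abel's theorem in coordinates}

Let $\omega$ be a primitive cube root of unity, and let $\mathcal O=\ZZ_2[\omega]$. Let $X_0$ be the stable curve over $\mathbb F_4$ with dual graph $G$ and rational components. Together with the lengths of Proposition~\ref{prop:lengths}, it is a metrized complex in the sense of \cite{AB}.

To a zero on a rail we associate the corresponding node of $X_0$. A zero $P$ at a vertex belongs to a crossing face, which we orient. A smooth point of the corresponding component is the zero of a function of degree one whose pole is the node outside the face. Let $\mu_P$ be the ratio of the values of this function at the exit and entry nodes. This is a coordinate on the component. For the two zeros of a row on a crossing face, we take the points with $\mu_P=\omega$ and $\mu_{P'}=\omega^2$.

We obtain a point of the $ad$-fold fibered power of the universal curve over $\overline{\mathcal M}_g$. Let $R$ be the completed local ring there, over $\mathcal O$. It is topologically generated by the following elements:
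\begin{itemize}
\item a smoothing parameter $t_e$ for each edge $e$;
\item two coordinates $t_P,t'_P$ with $t_Pt'_P=t_e$, for each zero $P$ on a rail $e$;
\item the differences $\mu_P-\omega$ and $\mu_{P'}-\omega^2$, for the zeros at vertices.
\end{itemize}
There are no other relations. Thus each segment has a \emph{parameter}, which is $t_e$, $t_P$ or $t_P'$.

Let $Z_j$ be the universal divisor formed by the zeros of row $j$. Lift all slopes from $\Lambda$ to $\ZZ^a$. At a vertex, the sum of the outgoing slopes of row $j$ plus its number of zeros there is independent of $j$. Choose a relative divisor $E$ in the smooth locus with this multidegree. For $\gamma\in H_1(G,\ZZ)$, let $t^{j,\gamma}$ be the product of the parameters of the segments of row $j$ along $\gamma$, each raised to its slope.

\begin{lemma}\label{lem:abel}
There are homomorphisms $U_j:H_1(G,\ZZ)\to R^\times$ with the following properties.
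\begin{enumerate}
\item[(a)] On the locus of smooth curves over $\K$, the class of $Z_j-E$ is the image of the character $\chi_j(\gamma)=U_j(\gamma)t^{j,\gamma}$ under the uniformization of the Jacobian.
\item[(b)] If $\gamma$ is a face on which $i$ crosses $j$, then $U_j(\gamma)/U_i(\gamma)\equiv\mu_P\mu_{P'}$ modulo the parameters.
\item[(c)] Let $\gamma$ be the pin. Let $T_1,T_2$ be the parameters of the segments joining it to the zeros of rows $i,j$ on the preceding face. Let $T_3,T_4$ be those for the rows $i',j$ on the following face. Then $\prod_lU_l(\gamma)^{k_l}-1$ lies in the ideal $(T_1,T_2,T_3,T_4)$. Its coefficient of $T_1$ is twice a unit, and its coefficient of $T_2$ is a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
Insert a rational component at each zero of row $j$ on a rail, so that $Z_j$ lies in the smooth locus. The nodes of the new curve have the parameters of the segments as their smoothing parameters. Pass to the universal cover of its formal completion, whose dual graph is a tree.

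Integrating the slopes of row $j$ attaches to each vertex of this tree a Laurent monomial in the parameters. These monomials generate an invertible fractional ideal $\mathcal I$. Near a node $xy=t$ with slope $m$, it is generated by $x^m$ times the monomial of the branch with coordinate $x$. By balancing, $\mathcal I(E-Z_j)$ has degree zero on every component. On a formal tree of rational curves such a line bundle is trivial, and has a generator $\varphi_j$ which is unique up to $R^\times$.

A deck transformation $\gamma$ multiplies $\mathcal I$ by $t^{j,\gamma}$. So it multiplies $\varphi_j$ by $U_j(\gamma)t^{j,\gamma}$ for some unit $U_j(\gamma)$. Thus $\varphi_j$ is an automorphic function with divisor $Z_j-E$ and multiplier $\chi_j$. The Jacobian of a Mumford curve is the quotient of the torus of such multipliers by a lattice, and the multiplier of an automorphic function maps to the class of its divisor \cite{MD}; see \cite[Chapter III]{FC} for families. This gives (a).

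For (b), set all the parameters equal to zero. The normalized reduction of $\varphi_j/\varphi_i$ is constant on two components of the face. On the other two it is the function used to define $\mu_P$ and $\mu_{P'}$.

For (c), work modulo $T_1,\dots,T_4$. The pin is then a closed subcurve of genus one. The normalized restriction of $\prod\varphi_l^{k_l}$ to its universal cover has no zeros or poles, since $k$ annihilates the slopes on the pin and on the four adjoining segments. So it is constant, and its multiplier is $1$.

To find the coefficient of $T_1$, set all other variables equal to zero. The curve is then constant, and the zero of row $i$ moves on a component of the pin. Take a coordinate on that component which vanishes at the outer node, and let $x_1,x_2$ be the other two nodes. Then $U_i(\gamma)$ is multiplied by
\[
\bigl((1-T_1/x_1)/(1-T_1/x_2)\bigr)^{\pm1}=1+(\text{unit})\,T_1+\cdots ,
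\]
and the other $U_l(\gamma)$ do not change. As $k_i=2$, the coefficient is twice a unit. The same computation applies to $T_2$, with $k_j=1$.
\end{proof}

\subsection{Solving the equations}

\begin{lemma}\label{lem:torus}
Let $\mathbb T$ be the affinoid torus over $\K$ on which the coordinates $t_1,\dots,t_m$ have prescribed rational valuations. For $1\leq\nu\leq m$, let $\Phi_\nu=c_\nu t^{A_\nu}(1+h_\nu)$, where $|c_\nu t^{A_\nu}|=1$ and $|h_\nu|<1$ on $\mathbb T$, and the integer matrix $A$ with rows $A_\nu$ is nonsingular. Then the equations $\Phi_\nu=1$ have a solution in $\mathbb T$. Their Jacobian is invertible if, on $\mathbb T$,
\begin{equation}\label{eq:weights}
\val(t_i\,\partial h_\nu/\partial t_i)+\val\bigl((A^{-1})_{i\nu'}\bigr)>0\qquad\text{for all }i,\nu,\nu'.
\end{equation}
\end{lemma}

\begin{proof}
The map $\Phi$ sends $\mathbb T$ to the unit torus. Its reduction is a translate of an isogeny, and so is finite. A morphism of affinoids with finite reduction is finite \cite[6.3.5]{BGR}. The two tori have the same dimension and the target is irreducible, so $\Phi$ is surjective. The logarithmic Jacobian is $A+B=(1+BA^{-1})A$, and by \eqref{eq:weights} all entries of $BA^{-1}$ have positive valuation.
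\end{proof}

Let $\mathcal Z$ be the moduli stack of smooth curves of genus $g$ with $a$ linearly equivalent effective divisors of degree $d$. Its expected dimension is $3g-3+ad-rg=N+ar$.

\begin{prop}\label{prop:lift}
Suppose that $N\geq0$ and $-\rho\geq b$. Then there is a continuous $\K$-point of $R$, with all $t_e\neq0$, which lies in $\mathcal Z$ and at which $\mathcal Z$ is smooth of dimension $N+ar$.
\end{prop}

\begin{proof}
The points of each $Z_j$ are distinct, and the uniformization map is \'etale. So it suffices to find a solution of the $rg$ equations $\chi_j=\chi_1$ at which their Jacobian has full rank. On each face we use a basis of the dual of $\Lambda$ which contains the vectors giving the trivial equations.

Set $\mu_P=\omega$ for the first zero of each row on each crossing face. By Lemma~\ref{lem:abel}(b) and the implicit function theorem, the equations corresponding to the trivial equations at the crossings determine the $\mu_{P'}$ as power series in the parameters, with coefficients in $\mathcal O$. Substitute these series in the other equations.

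The remaining coordinates are the $t_e$ and $t_P$. Let $\mathbb T$ be the torus on which the valuation of each parameter is the length of its segment. Each nontrivial equation of Proposition~\ref{prop:lengths} corresponds to an equation $c_\nu t^{A_\nu}(1+h_\nu)=1$. Here $c_\nu$ is a unit, and $h_\nu$ is an integral power series in the parameters without constant term. The closure equations say that $|t^{A_\nu}|=1$ on $\mathbb T$, and the $A_\nu$ are independent. If $t_i$ is a coordinate belonging to the edge $e$, then $\val(t_i\partial h_\nu/\partial t_i)\geq l_e$.

\medskip

If $N>0$, we make the system square and nonsingular by adding equations which fix some of the coordinates. After multiplying all lengths by a large integer, \eqref{eq:weights} holds, and Lemma~\ref{lem:torus} applies.

\medskip

Suppose that $N=0$. By Lemma~\ref{lem:abel}(c), the one remaining equation is
\[
2c_1T_1+c_2T_2+h=0 .
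\]
Here $c_1,c_2$ are units, and $h$ is an integral series in monomials, other than $T_1$ and $T_2$, each divisible by some $T_l$. We rewrite it as
\begin{equation}\label{eq:pin}
-\frac{2c_1T_1}{c_2T_2}\Bigl(1+\frac h{2c_1T_1}\Bigr)=1 .
\end{equation}
The leading factor has absolute value $1$, because $d_2-d_1=1$.

Put $l_0=\min_el_e$, so that $l_0\geq cM^{1/4}$. The face after the pin is about $\sigma^{-2}$ times as large as the face before it, so $\val T_3$ and $\val T_4$ exceed $d_1+l_0$. Hence every term of $h/(2c_1T_1)$ has valuation at least $l_0-1$. A term involving an edge $e$, other than the four rails adjoining the pin, has valuation at least $l_e-1$.

We add equations fixing the coordinates of the zeros in Proposition~\ref{prop:lengths}(i). These locations can be varied independently, so the system is now square, and by (i) it is nonsingular. It remains to check \eqref{eq:weights}.

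Let $t_i$ belong to a face of arc $1$, other than the junction, at distance $m$ from the pin. Take the faces from this one to the face before the pin. Their equations, together with \eqref{eq:pin}, give a square nonsingular subsystem of $A$ which involves only their own coordinates. The locations of the zeros can be eliminated with pivots $\pm1$. This leaves $O(m+1)$ equations, each with $O(1)$ nonzero coefficients of size $O(b)$. By Hadamard's inequality, the denominators in row $i$ of $A^{-1}$ have valuation $O((m+1)\log M)$. This is less than $c\,2^mM^{1/4}-1$.

For every other coordinate we use the crude bound $\val(\det A)=O(g^3)$, which is less than $2^g-1$. So Proposition~\ref{prop:lengths}(ii) gives \eqref{eq:weights}, and Lemma~\ref{lem:torus} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The assertion is invariant under $\L\mapsto K_X\otimes\L^{-1}$, which justifies the assumption $a\leq b$. The stack $\G^r_{g,d}$ is defined over $\mathbb Q$, so we may work over $\K$.

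Sernesi \cite{Se} proved that for $r\geq3$, $d\geq r+1$ and $d-r\leq g\leq\frac{r(d-r)-1}{r-1}$, there is a smooth linearly normal curve of degree $d$ and genus $g$ in $\PP^r$ whose normal bundle has $H^1=0$ and whose Petri map has maximal rank. The upper bound on $g$ is equivalent to $-\rho<b$. We may therefore assume that $-\rho\geq b$.

Let $(X,Z_1,\dots,Z_a)$ be the point given by Proposition~\ref{prop:lift}. Put $\L=\mathcal O_X(Z_1)$, and let $\psi_j$ be a section of $\L$ with divisor $Z_j$.

\medskip

We claim that the $\psi_j$ are linearly independent. Suppose that they span a space of dimension $a'<a$. Every component of $\G^{a'-1}_{g,d}$ has dimension at least $4g-3-a'(b-a+a')$. Choosing $a$ divisors in such a series adds $a(a'-1)$ parameters. The sum exceeds $N+ar$ by $(a-a')(b-a+a')>0$, which contradicts Proposition~\ref{prop:lift}.

Near our point, $\mathcal Z$ is therefore smooth of relative dimension $ar$ over $\G^r_{g,d}$. So $\G^r_{g,d}$ is smooth of dimension $N$ at the series spanned by the $\psi_j$.

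\medskip

It remains to treat completeness and the Petri map. Let $\Omega$ be the module of sections of the dualizing sheaf on the stable model of $X$. Taking residues identifies its reduction with $H_1(G,\overline{\mathbb F}_2)$. Let $\Omega_j\subset\Omega$ be the saturated submodule of forms vanishing on $Z_j$. Its reduction $\overline\Omega_j$ has dimension $h^1(\L)$, which is at least $b$. Let $F\subset H_1(G,\overline{\mathbb F}_2)$ be the hyperplane spanned by the faces.

A form in $\overline\Omega_j$ has residue zero on each rail which carries a zero of row $j$, since $dx/x$ has no zeros on the inserted component. Suppose that the form lies in $F$. Then it has coefficient zero on each face where row $j$ has a zero on a rail.

The same holds on a face where row $j$ is crossed. Indeed, the two neighboring faces have coefficient zero. So on a component containing one of the two zeros, the form is again a multiple of $dx/x$, and this multiple must vanish.

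Thus $\overline\Omega_j\cap F$ lies in the span of the faces with $z_{n,j}=0$. For a special row there are $b-1$ such faces. For an ordinary row there are $b$, and $\overline\Omega_j\subset F$, because the row has a zero on both rails of junction $s$. In both cases $\dim\overline\Omega_j\leq b$, so equality holds throughout.

It follows that $h^1(\L)=b$, and the series is complete. It also follows that $\overline\Omega_j$ contains every face with $z_{n,j}=0$, and that $\overline\Omega_j\not\subset F$ for special $j$. No $S_n$ is empty, so the $\overline\Omega_j$ span $H_1(G,\overline{\mathbb F}_2)$. By Nakayama's lemma,
\[
H^0(K_X)=\sum_j\psi_j\cdot H^0(K_X\otimes\L^{-1}),
\]
which says that the Petri map is surjective.

Smoothness, completeness and surjectivity are open conditions. The cokernel of the Petri map is dual to the tangent space of the fiber of $\G^r_{g,d}\to\mathcal M_g$. So our component is generically finite over its image, which has codimension $-\rho$. \qed

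\subsection{Application to rigid curves}

\begin{proof}[Proof of Corollary~\ref{cor:rigid}]
Here $N=0$ and $-\rho\geq b$. The series constructed above has no base points, because on each face some row has no zero. So it defines a nondegenerate map $f:X\to\PP^r$ of degree $d$. Near this map, the space of pairs $(X,f)$ is a $\mathrm{PGL}_{r+1}$-torsor over $\G^r_{g,d}$. Its tangent space $H^0(N_f)$ is therefore $\mathfrak{pgl}_{r+1}$. Since
\[
\chi(N_f)=ad-(r-3)(g-1)=N+a^2-1,
\]
we conclude that $H^1(N_f)=0$.
\end{proof}

\appendix
\section{Connecting words and simultaneous approximation}

The \emph{state} of a word at a given step is the current $4$-set together with the element which entered last.

\begin{lemma}\label{lem:words}
There is an absolute constant $C$ with the following property. Let $5\leq|I|\leq Q+20$, and let $F\in\ZZ^I$ satisfy
\[
F\cdot\one\equiv0\pmod4,\qquad\min F\geq C(1+\max F-\min F).
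\]
Then any state can be joined to any other by a word on $I$ whose new terms satisfy $\sum_n\one_{S_n}=F$.
\end{lemma}

\begin{proof}
On five rows, a word is a sequence of omitted rows in which any three consecutive terms are distinct. So the directed graph of states is strongly connected when $|I|=5$. Passing from one $5$-set to another through common $4$-sets gives the same conclusion for all $I$.

The closed words of periods three and four on five rows show that each $\one_S$ is a difference of occurrence vectors of closed words. So these vectors generate the lattice defined by $F\cdot\one\equiv0\pmod4$. They span a full-dimensional cone which is invariant under permutations, and so contains $\one$ in its interior.

A finitely generated semigroup contains a translate of the set of all points of its group which lie in its cone. Now take a path between the two given states which visits every state, and splice in suitable closed words.
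\end{proof}

The next lemma is a quantitative form of Kronecker's theorem, proved by the classical method of positive trigonometric kernels.

\begin{lemma}\label{lem:kronecker}
Let $m\leq Q+20$, $V\in\ZZ^m$, $\theta^0\in\RR$ and $x^0\in\RR^m$. Suppose that $k\cdot(x^0+\theta^0V)\in\ZZ$ for every $k\in\ZZ^m$ with $k\cdot\one=0$, $\|k\|_\infty\leq M$ and $|k\cdot V|\leq M$. If $M$ is large, there are $p\in\ZZ^m$ and $\theta,c\in\RR$ with
\[
|\theta-\theta^0|\leq M^{-1/3},\qquad\|p-\theta V-c\one-x^0\|_\infty\leq M^{-1/3}.
\]
\end{lemma}

\begin{proof}
The function $\Psi(y)=\prod_{i=0}^m\cos^{2M}(\pi y_i)$ has nonnegative Fourier coefficients, supported on frequencies of norm at most $M$. Its constant coefficient is at least $(2M+1)^{-m-1}$.

Integrate $\Psi(\theta-\theta^0,\theta V+c\one+x^0)$ over $(\theta,c)\in(\RR/\ZZ)^2$. Only the frequencies $(-k\cdot V,k)$ with $k$ as in the statement contribute, and by hypothesis each contributes its Fourier coefficient. So at some point the integrand is at least $(2M+1)^{-m-1}$. Since $\cos^{2M}(\pi y)\leq\exp(-\pi^2My^2)$ for $|y|\leq1/2$, each argument of $\Psi$ at that point is within $M^{-1/3}$ of an integer.
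\end{proof}

\end{document}
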